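\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\De}{\Delta}
\newcommand{\bg}{{\bf g}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cN}{{\mathcal N}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\title{\sc discretely self-similar naked singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Numerical work of Choptuik indicates that a collapsing scalar field can form a naked singularity that is discretely self-similar. We construct such singularities, with any echoing period, in the regularity class of Christodoulou's continuously self-similar examples. We also answer a question of Cicortas and Kehle by showing that their small exterior regions admit no smooth interior.
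\end{abstract}

A spherically symmetric solution $(M,\bg,\phi)$ of the Einstein-scalar field equations
$${\rm Ric}=2\,d\phi\otimes d\phi,\qquad \Box\phi=0,$$
is called \emph{discretely self-similar}, with echoing period $\De>0$, if there is a diffeomorphism $\varphi$ of $M$ that commutes with rotations and satisfies
$$\varphi^*\bg=e^{2\De}\bg,\qquad \varphi^*\phi=\phi.$$
It is \emph{continuously} self-similar if the metric is scaled nontrivially by a whole one-parameter group of diffeomorphisms commuting with rotations. The maximal development of asymptotically flat data on an outgoing light cone has a \emph{naked singularity} if its null infinity is incomplete. This means that the ingoing radial null geodesics leaving the cone, normalised so that the area radius $r$ initially decreases at unit rate, have bounded affine length as their starting point goes to infinity.

Christodoulou \cite{C94} constructed naked singularities from a continuously self-similar ansatz, with $\phi$ of class $C^{1,\alpha}$ initially. The later examples for scalar fields and for vacuum, e.g.\ \cite{Singh,Z1,Z2,RSR}, are also modelled on continuous self-similarity. The singularities that Choptuik \cite{Cho} observed numerically are instead discretely self-similar, so they cannot be found from an ODE; see also \cite{Gundlach}. There are two partial constructions. Reiterer and Trubowitz \cite{RT} found, with computer assistance, a smooth discretely self-similar solution on a neighbourhood of the past of a singular point. Cicortas and Kehle \cite{CK} built smooth \emph{exterior} regions, running from the past light cone of the singular point to null infinity, whose data on that cone are small and discretely self-similar. They point out that no whole discretely self-similar naked singularity had been constructed, and they pose the open problem of whether any of their exteriors can be filled in smoothly. In this note we give such a construction and settle that problem.

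We write $\bg=-g\bar g\,du^2-2g\,du\,dr+r^2d\sigma_{S^2}$, where $u$ is proper time on the centre $r=0$. Given $h=\partial_r(r\phi)$, set
\begin{equation}\label{defs}
\begin{gathered}
\phi=\frac1r\int_0^r h\,dr,\qquad \theta=h-\phi,\qquad g=\exp\int_0^r\theta^2\,\frac{dr}r,\\
\bar g=\frac1r\int_0^r g\,dr,\qquad a=\frac{g-\bar g}{2r}=\frac1{2r^2}\int_0^r\theta^2g\,dr.
\end{gathered}
\end{equation}
By \cite{C86}, the field equations with a regular centre are equivalent to
\begin{equation}\label{main_eq}
Dh=a\theta,\qquad\text{where }D=\partial_u-\tfrac12\bar g\,\partial_r.
\end{equation}
A solution is \emph{classical} where $h$ is $C^1$. The lines of constant $u$ are the \emph{outgoing rays}, and the integral curves of $D$ are the \emph{ingoing rays}. The Hawking mass $m$ is given by $\mu:=2m/r=1-\bar g/g\in[0,1)$.

\begin{thm}\label{main_thm}
For each $\De>0$ and $\ep>0$ there is a solution on $\{u<0,\ r\geq0\}$, with $|h|,|\phi|,\mu\leq\ep$, that is discretely self-similar under $\varphi(u,r)=e^\De(u,r)$, is not continuously self-similar, and has the following properties.
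\begin{enumerate}
\item[(i)] The function $h$ is continuous, and it is $C^1$ away from one ingoing ray $\cC=\{r=r_c(u)\}$, which ends at $(0,0)$.
\item[(ii)] On the cone $u=-1$ we have $|\partial_rh|\leq C|r-r_c|^{\alpha-1}$ near $\cC$, for some $\alpha\in(0,1)$. As $r\to\infty$ we have $h=O(r^{-3})$ and $\partial_rh=O(r^{-4})$, and the mass is bounded.
\item[(iii)] The region $-1\leq u<0$ is the maximal development of the data on $u=-1$. Its scalar curvature is unbounded along the centre, and its null infinity is incomplete.
\end{enumerate}
\end{thm}

Thus $\phi$ is initially $C^{1,\alpha}$ and $h$ is absolutely continuous, just as in \cite{C94}. The proof gives one such solution for every small nonconstant periodic profile of $\phi$ along the centre. None of them is Choptuik's solution, which is large and smooth. In fact the loss of regularity at $\cC$ is forced by smallness. To state this, write $\zeta=d\phi/d\log r$ for the derivative along ingoing rays; the corresponding derivative along outgoing rays is $\theta$.

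\begin{thm}\label{no_fill}
There is a universal $\ep_0>0$ with the following property. Suppose a solution is classical on $\{u_0\leq u<u_1,\ 0\leq r\leq r_c(u)\}$, where $\cC=\{r=r_c(u)\}$ is an ingoing ray with $r_c\to0$ as $u\to u_1$, and that all other ingoing rays in this region reach the centre before time $u_1$. If $|\theta|,|\zeta|\leq\ep_0$ on $\cC$, then $\mu\to0$ along $\cC$.
\end{thm}

The interior is not assumed to be small or self-similar. This matters because the extension principle of \cite{C93} only shows that a smooth interior would have to be large somewhere, as noted in \cite{CK}.

On the inner boundary $\cC$ of an exterior from \cite{CK}, the functions $\phi$, $\theta$ and $\mu>0$ are periodic in $\log r$, and $|\phi|+|\zeta|\lesssim\sqrt\kappa$, where $\kappa\ll1$ is the mean of $\zeta^2$. By \eqref{main_eq} we have $h=\phi$ at the extrema of $h$ on $\cC$, so $|\theta|\leq2\sup|\phi|\lesssim\sqrt\kappa$ too. A smooth fill-in would be a region as in Theorem \ref{no_fill}. Since $\mu$ does not tend to zero, \emph{no smooth fill-in exists} once $\kappa$ is small enough for these bounds to lie below $\ep_0$.

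The proof of Theorem \ref{main_thm} follows the way in which Topping \cite{Topping} obtained Ricci flow breathers. He does not search for a periodic orbit. He takes a problem that is uniquely solvable for data that degenerate at a puncture, gives the data a discrete scaling symmetry, and lets uniqueness pass the symmetry to the solution. Our puncture is the singular point. The Cauchy problem is of no use here, because a dilation moves the initial cone. Instead we prescribe $h$ where the ingoing rays \emph{end}, either on the centre or on $u=0$, both of which are preserved by dilations.

Label an ingoing ray by $v<0$ if it reaches the centre at time $u=v$, and by $v>0$ if it reaches $u=0$ at radius $v/2$. Then $(u,v)$ ranges over $Q=\{u<0,\ v\geq u\}$, and $D$ is differentiation in $u$ at fixed $v$. Write $v_+=\max(v,0)$ and $v_-=\min(v,0)$. Given a function $p$ on $(-\infty,0)$, extended by zero to $v>0$, we seek $\la=\partial_vr$ and $h$ such that for $v\neq0$,
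\begin{equation}\label{P}
D\la=-a\la,\qquad Dh=a(h-\phi),\qquad (\la,h)=(\tfrac12,p(v))\ \text{ at }u=v_-.
\end{equation}
Here $r=\int_u^v\la\,dv$, and $\phi$ and $a$ are computed from \eqref{defs} with $dr=\la\,dv$. We use the scale-invariant norm
$$\|(a,\phi)\|=\sup_Q\Big(\frac{|a|}{A}+|\phi|\Big),\qquad A(u,v)=\frac{|u|}{(|u|+v_+)^2}.$$

\begin{thm}\label{wp_thm}
There are universal constants $\delta\in(0,\frac1{20}]$ and $C$ such that if $p$ is $C^1$ on $(-\infty,0)$ and $|p|+|up'|\leq\ep\leq\delta^2$, then \eqref{P} has exactly one solution with $(a,\phi)$ continuous on $Q$ and $\|(a,\phi)\|\leq\delta$. With $x=(v-u)/|u|$, it satisfies $x/2\leq r/|u|\leq x$ and
\begin{equation}\label{bounds}
\begin{gathered}
|h|,|\phi|\leq\ep,\qquad |\theta|\leq C\ep\min(x,x^{-1}),\\
0\leq|u|a\leq C\ep^2\min(x,x^{-2}),\qquad 1\leq g\leq1+C\ep^2\leq 2.
\end{gathered}
\end{equation}
In the coordinates $(u,r)$ it is a classical solution of \eqref{main_eq} away from the ingoing ray $\cC=\{v=0\}$. On the centre, $\phi=p(u)$ and $\partial_r\phi=p'(u)$.
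\end{thm}

To see what to expect, switch off gravity, so that $a=0$ and $h=p(v)$. If $p$ is periodic in $\log|v|$, then $h$ oscillates infinitely often at $\cC$ and is discontinuous there. With gravity, the term $ah$ in \eqref{P} damps $h$ as we follow a ray into the past. Rays close to $\cC$ are damped for a long time, and this will restore continuity.

We shall need some standard forms of the field equations; see \cite{C86,C93}. A prime and a dot denote $d/d\log r$ along outgoing and ingoing rays respectively (except in $p'$). With $k=\mu/(1-\mu)$,
\begin{equation}\label{null}
\begin{aligned}
\zeta'&=-\theta-k\zeta, &\qquad 2m'&=r(1-\mu)\theta^2, &\qquad \bar g'&=k\bar g,\\
\dot\theta&=-\zeta-k\theta, & 2\dot m&=r(1-\mu)\zeta^2.
\end{aligned}
\end{equation}
In terms of $\xi=\bar g\zeta$ this gives
\begin{equation}\label{xi}
\xi'=-\bar g\theta,\qquad -2Dm=\frac{\xi^2}{2g}.
\end{equation}
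From \eqref{defs} we have $\partial_r\bar g=2a$ and $\partial_ra=\theta^2g/(2r^2)-2a/r$. Differentiating \eqref{main_eq}, we find that a classical solution satisfies
\begin{equation}\label{hr}
D\partial_rh=2a\,\partial_rh+S,\qquad S=\theta\Big(\frac{\theta^2g}{2r^2}-\frac{3a}r\Big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{main_thm}]
Take a nonconstant $C^1$ function $p$ with $p(e^\De u)=p(u)$, for example a multiple of
$$\sin\Big(\frac{2\pi}\De\log|u|\Big),$$
and make it small enough that Theorem \ref{wp_thm} applies and \eqref{bounds} gives the required bounds on $h$, $\phi$ and $\mu=2ra/g$. Let $(a,\phi)$ be the resulting solution. The pair
$$\big(e^\De a(e^\De u,e^\De v),\ \phi(e^\De u,e^\De v)\big)$$
has the same norm, and solves \eqref{P} with the data $p(e^\De\,\cdot)=p$. By uniqueness the two pairs coincide. Hence $h$, $\phi$, $g$, $\bar g$ are invariant under $(u,v)\mapsto e^\De(u,v)$, while $r$ is multiplied by $e^\De$. This says that $\varphi^*\bg=e^{2\De}\bg$ and $\varphi^*\phi=\phi$.

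Next we examine the solution near $\cC$. The function $|u|a(u,0)$ is periodic in $\log|u|$. By \eqref{defs} it is positive whenever $p'(u)\neq0$, because $\theta/r\to p'(u)$ at the centre. Its mean $\kappa$ therefore lies in $(0,\delta]$. Integrating \eqref{P} gives
\begin{equation}\label{avg}
h(u,v)=p(v)\,e^{-\int_u^{v_-}a}+\int_u^{v_-}(a\phi)(w,v)\,e^{-\int_u^wa}\,dw,
\end{equation}
with all integrals taken along the ray $v$. This is a weighted average of bounded quantities. Since $a$ and $\phi$ are continuous on $Q$ and $\int^0a(w,0)\,dw=\infty$, it converges as $v\to0$ from either side, locally uniformly in $u$, to $\int_u^0(a\phi)(w,0)e^{-\int_u^wa}dw$. This proves (i).

From $a\leq\delta A$ we have $\la(w,v)\leq C(1+|w/v|)^\delta$. Also $|\partial_ra|\leq Cw^{-2}$ on the ray $u=w$, by \eqref{bounds}. Consequently $|a(w,v)-a(w,0)|\leq C|w|^{\delta-2}|v|^{1-\delta}$ for $|v|\leq|w|$. For $0<|v|\leq\frac12$ we deduce that
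$$\log\la(-1,v)=\int_{-1}^{-|v|}a(w,0)\,dw+O(1)=\kappa\log\frac1{|v|}+O(1).$$
Thus on $u=-1$, the quantities $\la$ and $|r-r_c|$ are comparable to $|v|^{-\kappa}$ and $|v|^{1-\kappa}$ respectively.

By \eqref{P} and \eqref{hr} we have $D(\la^2\partial_rh)=\la^2S$. At the end of the ray $v$, the value of $\la^2\partial_rh$ is $p'(v)/2$, which is zero for $v>0$. By \eqref{bounds},
$$|S(w,v)|\leq \frac{Cw^2}{(|w|+v_+)^4}.$$
Integrating along the ray, we find on $u=-1$ that $\la^2|\partial_rh|\leq C/|v|$ for $0<|v|\leq\frac12$, and that $|\partial_rh|\leq Cv^{-4}$ for $v\geq1$. The first bound yields
$$|\partial_rh|\leq C|v|^{2\kappa-1}\leq C|r-r_c|^{\alpha-1},\qquad\alpha=\frac\kappa{1-\kappa}.$$
The second yields $h=O(r^{-3})$, because $h\to0$ at infinity by \eqref{avg}. As $2m=2r^2a/g\leq C|u|$, we have (ii). The same estimates hold on the other outgoing rays, locally uniformly in $u$.

All the field equations hold across $\cC$. Indeed, the only one not built into \eqref{defs} and \eqref{main_eq} is the second equation of \eqref{xi}. Away from $\cC$, a computation from \eqref{defs} and \eqref{main_eq} shows that $4gDm+\xi^2$ is independent of $r$. This quantity vanishes at the centre. It is continuous across $\cC$, since the integrals in \eqref{defs} can be differentiated along $D$ with integrands that are $O(\la)$ near $\cC$. Hence it vanishes everywhere.

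Christodoulou \cite{C93} proved that data for which $h$ has bounded variation have a unique maximal development in the class of solutions of bounded variation, and that in this class $\mu$ tends to zero at every point of the centre. Our solution is in this class: it is classical away from $\cC$, and near $\cC$ the function $h$ is absolutely continuous on outgoing rays, locally uniformly in $u$. Along $\cC$, the function $\mu$ is periodic and not identically zero. The development therefore cannot contain the point $(0,0)$ or its future, so it is exactly the region $-1\leq u<0$. The affine parameter along an ingoing ray is proportional to $\int\la g\,du$, and $\la$ decreases with $u$. The normalised affine length of each ray $v>0$ is thus at most $\frac12\sup g\leq1$, and null infinity is incomplete.

Finally, the scalar curvature at the centre is $2|\nabla\phi|^2=-2p'(u)^2$, which is unbounded. A one-parameter group of homotheties would preserve the centre and rescale the proper time $|u|$ that remains before the singularity. It would therefore force $|up'(u)|$ to be constant, which is impossible for a nonconstant periodic $p$.
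\end{proof}

\begin{proof}[Proof of Theorem \ref{wp_thm}]
Let $(a,\phi)$ be a continuous \emph{complex-valued} pair with $\|(a,\phi)\|\leq2\delta$. Solve the linear ODEs \eqref{P} for $\la$ and $h$. Then use \eqref{defs} to define a new pair $T(a,\phi)=(\hat a,\hat\phi)$, with $\theta=h-\hat\phi$. We seek a fixed point of $T$.

The hypotheses are scale invariant, so it suffices to estimate $T$ on $u=-1$, where $x=v+1$. Let $\Lambda(v)=\int_{-1}^{v_-}A(w,v)\,dw$. Then $\Lambda=\log(1/|v|)$ for $v<0$, while $\Lambda\leq\min(\log(1+1/v),v^{-2})$ for $v>0$. As $2\delta\leq\frac1{10}$,
$$\Lambda e^{2\delta\Lambda}\leq C\min(x,x^{-2})W,\qquad\text{where }W=\max(1,|v|^{-1/5}).$$
Here and below in this proof, $C$ is independent of $\delta$. Gronwall's inequality gives
$$|2\la-1|\leq C\delta\min(x,x^{-2})W,\qquad |h-p(v)|\leq C\delta^2\min(x,x^{-2})W.$$
It follows that $|2r-x|\leq C\delta x$, so $|r|$ is comparable to $x$ if $\delta$ is small. Since $|p(v)-p(-1)|\leq C\ep x$, it also follows that
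$$|h-p(-1)|\leq C\delta^2xW\quad\text{for }x\leq2,\qquad |h|\leq C\delta^2x^{-2}\quad\text{for }x\geq2.$$
Now $W^3$ is locally integrable. Taking averages against $\la\,dv$, we find that $|\hat\phi-p(-1)|\leq C\delta^2x$ for $x\leq2$, and $|\hat\phi|\leq C\delta^2/x$ for $x\geq2$. Therefore
$$|\theta|\leq C\delta^2\min(x,x^{-1})W,\qquad |\log g|\leq C\delta^4,\qquad |\hat a|\leq C\delta^4\min(x,x^{-2}).$$
Thus $\|T(a,\phi)\|\leq C\delta^2$. By dominated convergence, $T(a,\phi)$ is continuous on $Q$, with $(\hat a,\hat\phi)=(0,p)$ on the centre, and its value at each point depends holomorphically on $(a,\phi)$ along complex lines. As in \cite{EH}, Cauchy's estimate now shows that $T$ has Lipschitz constant at most $C\delta^2/\delta$ on the closed ball of radius $\delta$. We fix $\delta$ so small that $T$ is a contraction of this ball. This proves existence and uniqueness.

The real pairs in the ball with $a\geq0$ and $|\phi|\leq\ep$ form a closed set. It is preserved by $T$, because \eqref{avg} then gives $|h|\leq\ep$. Hence it contains the fixed point. For the fixed point we thus have $\la\geq\frac12$ and $|h-p(v)|\leq2\ep\min(1,\delta\Lambda)$. Repeating the estimates above with this bound gives \eqref{bounds}.

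For each $u$, the map $v\mapsto r$ is an increasing homeomorphism from $[u,\infty)$ to $[0,\infty)$, and
$$Dr=-\tfrac12-\int_0^ra\,dr=-\tfrac12\bar g.$$
The lines of constant $v$ are therefore ingoing rays, and \eqref{main_eq} holds along them.

It remains to differentiate in $v$. Near the centre, $h-p(v)$ and $\la-\frac12$ are $O(x^2)$. Hence $\theta/r\to p'(u)$ and $a/r\to p'(u)^2/6$ there. Consequently
$$\partial_v\phi=\frac{\la\theta}r\qquad\text{and}\qquad\partial_va=\la\Big(\frac{\theta^2g}{2r^2}-\frac{2a}r\Big)$$
are continuous for $v\neq0$, up to the centre. By \eqref{bounds} they stay bounded as $u\to0$, locally uniformly in $v>0$. We may thus differentiate the ODEs \eqref{P} with respect to the parameter $v$. So $h$ is $C^1$ for $v\neq0$, with $\partial_vh=p'(v)$ at the end of each ray.
\end{proof}

For Theorem \ref{no_fill} we must rule out a tiny, strongly gravitating core that leaks its mass slowly. The first step is to show that a region from which light can still reach the centre is never close to being trapped.

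\begin{lem}\label{buch}
There is a universal constant $K$ such that $k\leq K$ in every classical solution defined on a triangle bounded by the centre, an outgoing ray and an ingoing ray.
\end{lem}

\begin{proof}
Consider two ingoing rays $r_1(u)<r_2(u)$, and use subscripts for values along them. Recall that $g$ and $\bar g$ increase with $r$. In particular, $0\leq-Dr_1\leq-Dr_2$. By \eqref{null}, \eqref{xi} and the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
(\xi_2-\xi_1)^2\leq\int_{r_1}^{r_2}\frac{\bar g}g\theta^2\,dr\int_{r_1}^{r_2}\frac{g\bar g}{r^2}\,dr\leq2(m_2-m_1)\frac{\bar g_2}{r_1^2}\int_{r_1}^{r_2}g\,dr.
\end{equation}

Put $\eta=\frac1{48}$, and fix $d\in(0,\eta/4]$ with $8d\log(2/\eta)<\eta/2$. We claim that two points on a common ray, of either kind, satisfy
\begin{equation}\label{thin}
2(m_2-m_1)\leq\eta r_2\qquad\text{if }0\leq r_2-r_1\leq dr_2.
\end{equation}
This is a weak form of the trapped surface criterion of \cite{C91}, and we repeat the argument from there. The field equations and the hypothesis are invariant under time reversal, so we may suppose that the common ray is outgoing.

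Scale so that $r_2=1$, and suppose that $B:=2(m_2-m_1)>\eta$. Follow the ingoing rays through the two points until $r_2=\eta/2$. Throughout, $r_2-r_1\leq d$ and so $r_1\geq r_2/2$. Since $\log(g_2/g_1)\geq B/r_2$ and $B/r_2\leq 1$, we have $g_2-g_1\geq g_2B/(2r_2)$. By \eqref{xi} and \eqref{CS}, as long as $B>0$,
$$-DB=\frac{\xi_2^2}{2g_2}-\frac{\xi_1^2}{2g_1}\leq\frac{(\xi_2-\xi_1)^2}{2(g_2-g_1)}\leq\frac{d\,\bar g_2r_2}{r_1^2}\leq-8d\,D\log r_2.$$
At the final time we thus have $2m_2\geq B>\eta/2=r_2$. This contradicts $\mu<1$, and proves \eqref{thin}.

Now suppose that $\gamma:=1-\mu\leq\min(\frac1{384},\frac d4)$ at some point, and scale so that $r=1$ there. Let $r_2$ be the ingoing ray through this point, and let $r_1$ be the one through the point $r=\frac12$ of the same outgoing ray. Since $r_2$ reaches the centre, we can follow the two rays until $2m_2$ has dropped from $1-\gamma$ to $1-2\gamma$. Because $r_2>2m_2$, each radius drops by at most $2\gamma$ in this time. Hence throughout,
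$$r_1\geq\tfrac14,\qquad r_2-r_1\geq\tfrac14,\qquad \bar g_2/g_2=1-\mu_2\leq3\gamma.$$
From $g_1(r_2-r_1)\leq\int_{r_1}^{r_2}g\,dr\leq\bar g_2$ we obtain $g_1\leq12\gamma g_2$, and \eqref{CS} gives $(\xi_2-\xi_1)^2\leq16\bar g_2^2$. Therefore
$$-2Dm_2=\frac{\xi_2^2}{2g_2}\leq\frac{\xi_1^2+16\bar g_2^2}{g_2}\leq24\gamma(-2Dm_1)+96\gamma(-Dr_2).$$
Integrating, we see that $2m_1$ drops by at least $(1-192\gamma)/24\geq\eta$, while $r_1$ drops from $\frac12$ by at most $d/2$. This contradicts \eqref{thin} on the ingoing ray $r_1$. So $1-\mu$ has a universal positive lower bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{no_fill}]
All constants $C$ in this proof are universal. On $\cC$ we have $2m=\int_0^r(1-\mu)\zeta^2\,dr$, so $\mu\leq\ep_0^2$. Let $\beta\leq2\ep_0^2$ be the upper limit of $\mu+\theta^2$ along $\cC$, and suppose for a contradiction that $\beta>0$. After increasing $u_0$, we have $\mu+\theta^2\leq2\beta$ on $\cC$.

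Define $z=\beta r_c(u)/r$. Since $m$ increases along outgoing rays, $\mu\leq2z$. We call the set where $z\leq z_0:=\frac1{2000}$ the \emph{weak zone}. There $k\leq3z$. Along any ingoing ray, \eqref{null} gives
\begin{equation}\label{speed}
\frac{dr}{dr_c}=\frac{\bar g(u,r)}{\bar g(u,r_c)}=\exp\Big(-\int_r^{r_c}k\,\frac{dr}r\Big).
\end{equation}
This is at least $r/r_c$ in the weak zone, so there $z$ is nondecreasing towards the future along ingoing rays.

We first show that regularity at $\cC$ leaves almost no ingoing radiation in the weak zone. Let $X=r\partial_rh=\partial_r(r\theta)$. By \eqref{hr},
\begin{equation}\label{X}
\dot X=(1-2k)X+3k\theta-(1+k)\theta^3.
\end{equation}
We claim that at all sufficiently late times, throughout the weak zone,
\begin{equation}\label{weak}
|\theta|\leq5z^{1/2},\qquad|X|\leq1500z^{3/2}.
\end{equation}

Suppose that $|X|\leq z^{1/2}$ on the outgoing segment from a point of the weak zone to $\cC$. If $r\geq r_c/2$ at that point, then integrating $\partial_r(r\theta)=X$ from $\cC$ gives $|\theta|\leq4z^{1/2}$. If $r<r_c/2$, then \eqref{null} gives $\int_r^{2r}\theta^2dr\leq3zr$. We can then integrate from a point of $[r,2r]$ at which $\theta^2\leq3z$, and obtain $|\theta|\leq5z^{1/2}$. In either case the last two terms of \eqref{X} total at most $250z^{3/2}$ in modulus. Moreover $1-2k\geq\frac12$, and $\log r$ decreases towards the future. So while these bounds hold along an ingoing ray,
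\begin{equation}\label{Xest}
|X|\leq|X_{\rm init}|\,(r/r_{\rm init})^{1/2}+500z^{3/2}.
\end{equation}

On $\cC$ itself, $z=\beta$ and the bound on $\theta$ is known, so \eqref{Xest} shows that $|X|<1000\beta^{3/2}$ at some late point. As $h$ is $C^1$ up to $\cC$, the same holds on a short outgoing segment ending at that point. Consider the part of the weak zone swept out by the ingoing rays leaving this segment. With each of its points, it contains the outgoing segment to $\cC$ and the ingoing segment back to the initial one. As long as $|X|\leq z^{1/2}$ on this set, \eqref{Xest} improves the bound to $|X|\leq1500z^{3/2}\leq\frac34z^{1/2}$. By continuity, \eqref{weak} holds on the whole set. The innermost of these rays reaches the centre before time $u_1$, and from then on the set includes the entire weak zone. This proves the claim.

Let $F(u)$ be the value of $r\theta$ on $\cC$. By \eqref{null}, we have $|dF/dr_c|\leq3\ep_0$ and $(\zeta-\theta)'=-k(\zeta-\theta)-k\theta-X$. Integrating inwards from $\cC$, we find that in the weak zone at late times,
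\begin{equation}\label{static}
|r\theta-F|\leq C\beta r_c\,z^{1/2},\qquad|\zeta-\theta|\leq C(\ep_0+z^{3/2}).
\end{equation}
Taking $z=z_0$ and using \eqref{weak} gives $|F|\leq C\beta r_c$. Hence $\theta^2\leq C\beta^2\leq\beta/4$ on $\cC$, if $\ep_0$ is small. By the definition of $\beta$, there are then arbitrarily late outgoing rays that meet $\cC$ where $\mu\geq\beta/2$. Choose such a ray $\cN$, so late that \eqref{weak} and \eqref{static} hold from the time when $r_c$ was twice as large. Rescale so that $\beta r_c=1$ on $\cN$. Then
$$\tfrac12\leq2m\leq2\quad\text{at }\cN\cap\cC.$$
Write $F_*$ for the value of $F$ on $\cN$.

While $1\leq\beta r_c\leq2$, Lemma \ref{buch} and the bound $k\leq3z$ in the weak zone combine to give $k\leq\bar k(r):=C/(1+r)$. Define universal constants
$$C_1=2\exp\int_{1/4}^\infty\bar k\,\frac{dr}r,\qquad \omega=\frac1{5C_1},$$
and choose $r_*\in(0,\frac14]$ so that
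$$\frac{\omega^2}{4(1+K)}\int_{r_*}^1\frac{dr}{r^2}>2.$$
For a large $R$, let $\cD$ be the triangle bounded by $\cN$, the line $r=R$, and the past of the ingoing ray through the point $r=r_*$ of $\cN$. By \eqref{speed} and $k\leq\bar k$, the variation of $r_c$ over $\cD$ is at most $CR$, provided that $\ep_0$ is small enough for $CR\beta\leq1$ to hold. We fix $R$ large and then $\ep_0$ small. By \eqref{static} and $|dF/dr_c|\leq3\ep_0$, we can do this so that
$$|r\theta-F_*|\leq\omega/2,\qquad|r\zeta-F_*|\leq\omega/2$$
on the side $r=R$ of $\cD$, and so that the first inequality also holds on $\cN\cap\{r\geq R\}$. From each point of $\cD$, both rays run outwards to the side $r=R$ without leaving $\cD$. We can thus integrate the equations \eqref{null} for $\theta$ and $\zeta$ inwards from that side.

Suppose first that $|F_*|\leq\omega$. Let $n(r)$ be the maximum of $|\theta|$ and $|\zeta|$ over the points of $\cD$ with radius $r$. Then
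$$n(r)\leq \frac{2\omega}R+\int_r^R(1+\bar k)\,n\,\frac{dr}r,$$
so $rn(r)\leq C_1\omega=\frac15$ for $r\geq\frac14$. At the point $r=\frac14$ of $\cN$ we therefore have
$$2m\geq\frac12-\int_{1/4}^\infty\frac{dr}{25r^2}>\frac14,$$
contradicting $\mu<1$.

Otherwise, after changing the sign of $\phi$ if necessary, $F_*>\omega$. Now let $n(r)$ be the minimum of $\theta$ and $\zeta$ over the points of $\cD$ with radius $r$. Since $k\geq0$, as long as $n$ stays positive we have
$$n(r)\geq\frac\omega{2R}+\int_r^Rn\,\frac{dr}r.$$
Hence $n(r)\geq\omega/(2r)$ for all $r\in[r_*,R]$. By Lemma \ref{buch} and the choice of $r_*$, the value of $2m$ at $\cN\cap\cC$ is at least $\int_{r_*}^1(1-\mu)\theta^2dr>2$, which is again a contradiction. Thus $\beta=0$.
\end{proof}

\begin{rem}
Christodoulou \cite{C93} proved that data for which $h$ has small total variation have a causally geodesically complete development. Theorem \ref{main_thm} shows that smallness of $\sup|h|$ is not enough, even for absolutely continuous data with the decay in (ii). The examples of \cite{C94} do not show this. They have unbounded $\phi$, and when their self-similarity parameter is small, $\theta$ is large on the past cone of the singularity.
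\end{rem}

\begin{rem}
Our solutions are exactly self-similar all the way to null infinity, and yet they have finite Bondi mass. This is possible because $m\leq C|u|$, so that all of the mass has been radiated away by the time $u=0$. Uniqueness passes other symmetries of $p$ to the solution in the same way. For instance, the sine profile above satisfies $p(e^{\De/2}u)=-p(u)$. The metric then repeats after half a period while $\phi$ changes sign, as is observed for Choptuik's solution \cite{Gundlach}. In those observations the period takes the single value $\De\approx3.44$, whereas in the regularity class of \cite{C94} every period occurs.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Cho} M. W. Choptuik, \emph{Universality and scaling in gravitational collapse of a massless scalar field.} Phys. Rev. Lett. {\bf 70} (1993) 9--12.

\bibitem{C86} D. Christodoulou, \emph{The problem of a self-gravitating scalar field.} Comm. Math. Phys. {\bf 105} (1986) 337--361.

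\bibitem{C91} D. Christodoulou, \emph{The formation of black holes and singularities in spherically symmetric gravitational collapse.} Comm. Pure Appl. Math. {\bf 44} (1991) 339--373.

\bibitem{C93} D. Christodoulou, \emph{Bounded variation solutions of the spherically symmetric Einstein-scalar field equations.} Comm. Pure Appl. Math. {\bf 46} (1993) 1131--1220.

\bibitem{C94} D. Christodoulou, \emph{Examples of naked singularity formation in the gravitational collapse of a scalar field.} Ann. of Math. {\bf 140} (1994) 607--653.

\bibitem{CK} S. Cicortas and C. Kehle, \emph{Discretely self-similar exterior-naked singularities for the Einstein-scalar field system.} arXiv:2412.09540.

\bibitem{EH} C. J. Earle and R. S. Hamilton, \emph{A fixed point theorem for holomorphic mappings.} Proc. Sympos. Pure Math. {\bf 16} (1970) 61--65.

\bibitem{Gundlach} C. Gundlach, \emph{Understanding critical collapse of a scalar field.} Phys. Rev. D {\bf 55} (1997) 695--713.

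\bibitem{RT} M. Reiterer and E. Trubowitz, \emph{Choptuik's critical spacetime exists.} Comm. Math. Phys. {\bf 368} (2019) 143--186.

\bibitem{RSR} I. Rodnianski and Y. Shlapentokh-Rothman, \emph{Naked singularities for the Einstein vacuum equations: the exterior solution.} Ann. of Math. {\bf 198} (2023) 231--391.

\bibitem{Singh} J. Singh, \emph{A construction of approximately self-similar naked singularities for the spherically symmetric Einstein-scalar field system.} Preprint (2022).

\bibitem{Topping} P. M. Topping, \emph{Nontrivial breathers for Ricci flow.} Preprint (2021).

\bibitem{Z1} W. Zheng, \emph{Nonlinear stability of continuously self-similar naked singularities for the Einstein-scalar field equations I: main results.} arXiv:2605.16235.

\bibitem{Z2} W. Zheng, \emph{A construction of charged naked singularities for the Einstein--Maxwell-charged scalar field equations in 3+1 dimensions.} arXiv:2609.33168.

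\end{thebibliography}

\end{document}
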